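\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\tr}{\operatorname{tr}}
\newcommand\bR{\mathbb{R}}
\newcommand\bS{\mathbb{S}}
\newcommand\cF{\mathcal{F}}
\newcommand\cH{\mathcal{H}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\newcommand\cW{\mathcal{W}}

\begin{document}

\title[Existence of correctors]
{On the existence of correctors for fully nonlinear
elliptic equations in stationary ergodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Fully nonlinear elliptic equations, stochastic
homogenization, correctors, Liouville theorems}

\subjclass[2020]{35B27, 35J60, 60H25}

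\begin{abstract}
We prove that the cell problem for a fully nonlinear uniformly
elliptic equation in a stationary ergodic medium has a subquadratic
solution with stationary second-order derivatives. Neither convexity
of the equation nor mixing of the medium is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Caffarelli, Souganidis, and Wang showed in \cite{CSW} that, if a
uniformly elliptic $F(M,x,\omega)$ is stationary and ergodic in $x$,
then the solutions of
\begin{equation}
\label{eq.eps}
F(D^{2}u_{\varepsilon},x/\varepsilon,\omega)=f(x)
\end{equation}
converge as $\varepsilon\downarrow0$ to a solution of a nonrandom
equation $\bar F(D^{2}u)=f$. For linear equations this goes back to
Papanicolaou and Varadhan \cite{PV2} and Yurinskii \cite{Yu}. In the
periodic case, treated by Evans \cite{Ev}, one finds $\bar F(M)$ from
the cell problem
\begin{equation}
\label{eq.cell}
F(M+D^{2}v,x,\omega)=\bar F(M)\quad\text{in}\quad\bR^{d},
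\qquad \lim_{|x|\to\infty}\frac{v(x)}{|x|^{2}}=0,
\end{equation}
whose solutions are called correctors. The proof in \cite{CSW}
goes around \eqref{eq.cell} by means of an obstacle problem, and so
does the later proof by Armstrong and Smart \cite{AS1}. This left
open whether correctors exist in a general stationary ergodic medium.
As far as we know, the question has remained open even for linear
equations. The purpose of this article is to answer it in the
affirmative.

For other types of equations the answer varies. For linear equations
in divergence form, correctors with stationary gradients are produced
by the Lax--Milgram lemma on the probability space (see \cite{Ko},
\cite{PV1}). For first-order Hamilton--Jacobi equations, Lions and
Souganidis \cite{LS} showed that homogenization may take place
although there are no correctors. Cardaliaguet and Souganidis
\cite{CaS} gave sufficient conditions for their existence in the
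viscous case.

For equations like \eqref{eq.eps} much is known if the medium is
mixing. Caffarelli and Souganidis \cite{CS} obtained the first rate of
homogenization in the nonlinear case, and Armstrong and Smart
\cite{AS2} obtained an algebraic rate under a finite range of
dependence. For {\em linear\/} equations under independence
assumptions, correctors were constructed and sharply estimated by
Armstrong and Lin \cite{AL} and, on the lattice, by Guo and Tran
\cite{GT}. These constructions use a large-scale $C^{1,1}$ estimate,
which is derived from a rate of homogenization and from the smoothness
of solutions of the limit equation. In our situation both are missing.
Ergodicity alone provides no rate, and solutions of nonconvex
equations need not be in $C^{1,1}$ (see \cite{NV}).

Our approach comes from Krylov's paper \cite{Kr} on finite-difference
schemes for Isaacs equations. Its main tool is the following
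observation. The difference of two solutions of nearby nonlinear
equations, there $u(\cdot+h)$ and $u$, satisfies a linear equation
with measurable coefficients and a small free term. By the estimate of
Fang-Hua Lin \cite{Li}, the two Hessians are then close in
$\cL_{\gamma}$ for a small $\gamma>0$, whether or not $F$ is convex.
Related uses of this estimate are found in \cite{CS} and \cite{ASS}.

We apply the observation to the bounded solutions of
\begin{equation}
\label{eq.approx}
F(M+D^{2}v^{\varepsilon},x,\omega)=\varepsilon^{2}v^{\varepsilon}
\quad\text{in}\quad\bR^{d}
\end{equation}
with two different values of $\varepsilon$. These functions may be
very far apart. However, if Lin's estimate is written in a large ball
and averaged over $\omega$, the term containing the difference itself
disappears in the limit, and only the free term remains. It follows
that $D^{2}v^{\varepsilon}$ converges in probability. Such convergence
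says nothing yet about growth at infinity. In \cite{Kr} the small
exponent is raised by interpolation with a bound on the Hessians,
which we do not have. Instead we use Caffarelli's form of Lin's
estimate, in which the Hessian is replaced with the opening of
touching paraboloids. That quantity controls the function on all
scales at once (see Theorem \ref{thm.key}).

The same estimate shows that $\varepsilon^{2}v^{\varepsilon}$
converges, so that the theorem of \cite{CSW} is not used here and comes
out as a corollary. We give three further applications. The first is
an expansion of $D^{2}u_{\varepsilon}$. The second is a large-scale
$C^{1,1}$ estimate and a Liouville theorem for linear equations,
without the independence assumed in \cite{AL}. The third is the
differentiability of $\bar F$ for smooth convex $F$. Results like the
last two were obtained for equations in divergence form by Gloria,
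Neukamm, and Otto \cite{GNO} and by Armstrong, Ferguson, and Kuusi
\cite{AFK}, respectively.

The following notation is used throughout. By $\bS$ we mean the space
of symmetric $d\times d$ matrices with the operator norm $|M|$. A
number $\delta\in(0,1]$ is fixed,
$\bS_{\delta}=\{a\in\bS:\delta I\leq a\leq\delta^{-1}I\}$, and
$$
\cM^{+}(M)=\max_{a\in\bS_{\delta}}\tr aM,\quad
\cM^{-}(M)=\min_{a\in\bS_{\delta}}\tr aM,\quad
Q_{M}(x)=\tfrac12\langle Mx,x\rangle .
$$
We write $B_{r}(x)$ for the open ball and $B_{r}=B_{r}(0)$. All
equations and differential inequalities are for continuous functions
and are understood in the viscosity sense. The book \cite{CC} is our
reference for the stability of such solutions, the
Aleksandrov--Bakelman--Pucci (ABP) estimate, and the Krylov--Safonov
estimate. Unless stated otherwise, $N$ stands for constants depending
only on $d$ and $\delta$.

\section{Main results}
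\label{sec.main}

Let $(\Omega,\cF,P)$ be a probability space with a group
$\tau_{x}$, $x\in\bR^{d}$, of measure preserving transformations such
that $\tau_{x}\omega$ is jointly measurable. An event is called
invariant if it is preserved by every $\tau_{x}$. We suppose that the
group is ergodic, that is, invariant events have probability zero or
one. The argument $\omega$ is usually dropped.

\begin{assumption}
\label{as.main}
(i) The function $F(M,x,\omega)$ is measurable in $\omega$,
continuous in $(M,x)\in\bS\times\bR^{d}$, and
$F(M,x+y,\omega)=F(M,x,\tau_{y}\omega)$.

(ii) For a constant $K$ and all values of the arguments,
$|F(0,x)|\leq K$ and
\begin{equation}
\label{eq.ell}
\cM^{-}(M-M')\leq F(M,x)-F(M',x)\leq\cM^{+}(M-M').
\end{equation}

(iii) For every $\omega$, if $F(D^{2}u_{i},x)=f_{i}$, $i=1,2$, in an
open set and $f_{i}$ are continuous, then in this set
$$
\cM^{-}(D^{2}(u_{1}-u_{2}))\leq f_{1}-f_{2}\leq
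\cM^{+}(D^{2}(u_{1}-u_{2})).
$$
\end{assumption}

\begin{remark}
\label{rem.comp}
Condition (iii) is a form of the comparison principle. If, say, the
second inequality fails on a test polynomial $Q$, then near the point
of contact $u_{2}+Q$ is a strict supersolution of the equation for
$u_{1}$ and touches $u_{1}$ from above. Therefore, by \cite{IL},
condition (iii) holds under the assumption customary in this subject:
$$
|F(M,x)-F(M,y)|\leq\rho\big((1+|M|)|x-y|^{\kappa}\big)
$$
with a modulus of continuity $\rho$ and $\kappa>1/2$. This covers
Isaacs operators with Lipschitz coefficients. Condition (iii) also
holds if $F=\tr a(x)M$ with merely continuous $a$, because then
viscosity solutions are the same as strong solutions of class
$W^{2}_{p,loc}$, $p>d$ (see Theorem 7.1 of \cite{CC} and \cite{CCKS}).
\end{remark}

By a random field we mean a measurable mapping from $\Omega$ into
$C(\bR^{d})$ with the topology of locally uniform convergence. A field
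$h$ is stationary if $h(x+y,\omega)=h(x,\tau_{y}\omega)$, and then we
set
$$
\|h\|_{d}=\big(E|h(0)|^{d}\big)^{1/d}.
$$

\begin{definition}
\label{def.W}
A random field $w$ belongs to $\cW$ if, for all $\omega$ in an
invariant event of probability one,

(a) $w(x,\omega)=o(|x|^{2})$ as $|x|\to\infty$,

(b) $w(\cdot+y,\omega)-w(\cdot,\tau_{y}\omega)$ is an affine function
for every $y\in\bR^{d}$.
\end{definition}

Condition (b) says that the second-order derivatives of $w$ are
stationary. The set $\cW$ is a linear space containing all bounded
stationary fields. For $w\in C(\bR^{d})$ and $r\in(0,\infty]$ put
$$
\Theta_{r}(w)=\inf_{p\in\bR^{d}}\,\sup_{0<|x|<r}
\frac{|w(x)-w(0)-\langle p,x\rangle|}{|x|^{2}},\qquad
\Theta=\Theta_{\infty}.
$$
These functionals are lower semicontinuous and do not change if an
affine function is added to $w$. The supremum can be finite only for
$p=Dw(0)$, so that $\Theta_{r}\uparrow\Theta$ as $r\uparrow\infty$.

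In the following theorem, which is our main result,
$\gamma=\gamma(d,\delta)\in(0,1)$ is taken from Lemma \ref{lem.lin}
and $K_{M}=K+d|M|/\delta$.

\begin{theorem}
\label{thm.main}
(i) For every $M\in\bS$ there exist a number $\bar F(M)$ and a field
$v_{M}\in\cW$ which satisfies \eqref{eq.cell} almost surely. The number
is unique, and the field is unique up to a random affine function.
The function $\bar F$ satisfies \eqref{eq.ell}.

(ii) For all $M,M'\in\bS$ and $t>0$
\begin{equation}
\label{eq.stab}
\begin{gathered}
P(\Theta(v_{M})>t)\leq N(K_{M}/t)^{\gamma},\\
P(\Theta(v_{M}-v_{M'})>t)\leq N(|M-M'|/t)^{\gamma}.
\end{gathered}
\end{equation}

(iii) Let $v^{\varepsilon}$ be the bounded solution of
\eqref{eq.approx} and let
$e(\varepsilon)=\|\varepsilon^{2}v^{\varepsilon}-\bar F(M)\|_{d}$.
Then $e(\varepsilon)\to0$ as $\varepsilon\downarrow0$ and, for all
$t>0$,
\begin{equation}
\label{eq.conv}
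P(\Theta(v_{M}-v^{\varepsilon})>t)\leq N(e(\varepsilon)/t)^{\gamma}.
\end{equation}
\end{theorem}

The exceptional null set in (i) is allowed to depend on $M$.

\begin{remark}
Uniqueness fails without condition (b), even if $F$ depends only on
$M$, because there are solutions which are homogeneous of a degree
between one and two (see \cite{NV}).

Also, no rate can be attached to (a). Indeed, let $\omega_{k}$ be
independent and uniformly distributed modulo $2\pi$, let
$\xi_{k}\in(0,1)$ be rationally independent, and let
$F=\tr M-\sum_{k\geq1}2^{-k}\cos(\xi_{k}x_{1}+\omega_{k})$.
The corrector is a function $v(x_{1})$, and
$$
\frac{v(R)-2v(0)+v(-R)}{R^{2}}=\sum_{k\geq1}2^{1-k}\,
\frac{1-\cos\xi_{k}R}{(\xi_{k}R)^{2}}\cos\omega_{k}.
$$
The terms are independent and symmetric, so that for $R=1/\xi_{k}$ the
absolute value of the sum exceeds $2^{-k-2}$ with probability at least
$1/3$. Here $\xi_{k}$ may tend to zero as fast as we like.
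\end{remark}

Next we describe the second-order derivatives of solutions of
\eqref{eq.eps}. If $\cM^{-}(D^{2}w)\leq C$ and $\cM^{+}(D^{2}w)\geq-C$
for a constant $C$, then $w$ has a second-order Taylor expansion at
almost every point (see \cite{Tr} and Section 3 of \cite{CCKS}).
Pointwise values of $D^{2}w$ are understood in this sense. By (b) and
Fubini's theorem, $D^{2}v_{M}(0)$ exists almost surely. By
\eqref{eq.stab} it is continuous in probability with respect to $M$.
Hence it has a modification $\Psi(M,\omega)$ which is jointly
measurable. For any $M$ and $x$ we have
$\Psi(M,\tau_{x}\omega)=D^{2}v_{M}(x,\omega)$ almost surely.

\begin{theorem}
\label{thm.hess}
Let $G$ be a bounded domain of class $C^{2}$, $f\in C(\bar G)$, and
$g\in C(\partial G)$. Let $u_{\varepsilon},u\in C(\bar G)$ be the
solutions in $G$ of \eqref{eq.eps} and of $\bar F(D^{2}u)=f$,
respectively, which equal $g$ on $\partial G$. Then, as
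$\varepsilon\downarrow0$, almost surely $u_{\varepsilon}\to u$
uniformly in $G$, and
\begin{equation}
\label{eq.two}
D^{2}u_{\varepsilon}(x,\omega)-D^{2}u(x)
-\Psi\big(D^{2}u(x),\tau_{x/\varepsilon}\omega\big)\to0
\end{equation}
in measure on $G\times\Omega$.
\end{theorem}

The first assertion is the theorem of \cite{CSW}, and what is new here
is \eqref{eq.two}.

Now let $F=\tr a(x)M$, where $a$ is a stationary
$\bS_{\delta}$-valued field, continuous in $x$. By uniqueness,
$\bar F(M)=\tr\bar aM$ for a constant $\bar a\in\bS_{\delta}$. By first
taking $M$ from a basis of $\bS$, we choose $v_{M}$ to be linear in
$M$. Set $Lu=\tr aD^{2}u$ and
$$
\cH(\omega)=\{\ell+Q_{M}+v_{M}(\cdot,\omega):
\ell\ \text{is affine},\ \tr\bar aM=0\}.
$$
Almost surely, this is a space of solutions of $Lu=0$ of dimension
$d(d+3)/2$.

\begin{theorem}
\label{thm.lin}
For almost every $\omega$ the following holds.

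(i) For any $\alpha\in(0,1)$ there is an
$r_{*}=r_{*}(\alpha,\omega)<\infty$ such that, if
$r_{*}\leq r\leq R$ and $Lu=0$ in $B_{R}$, then
$$
\inf_{q\in\cH}\sup_{B_{r}}|u-q|\leq
N\Big(\frac rR\Big)^{2+\alpha}\sup_{B_{R}}|u|,\qquad
\inf_{\ell\ \text{\rm affine}}\sup_{B_{r}}|u-\ell|\leq
N\Big(\frac rR\Big)^{2}\sup_{B_{R}}|u|,
$$
where $N=N(d,\delta,\alpha)$.

(ii) If $Lu=0$ in $\bR^{d}$ and $u=O(|x|^{\nu})$ at infinity for some
$\nu<3$, then $u\in\cH$. In particular, if $u=o(|x|^{2})$, then $u$ is
affine.
\end{theorem}

Our last result says that homogenization commutes with linearization.

\begin{theorem}
\label{thm.C1}
In addition to Assumption \ref{as.main}, let $F$ be convex or concave
in $M$, let its gradient $D_{M}F$ exist and be continuous in $(M,x)$,
and suppose that, for some $\kappa\in(0,1]$,
$$
|F(M,x)-F(M,y)|\leq K(1+|M|)|x-y|^{\kappa}.
$$
Then $\bar F\in C^{1}(\bS)$, and $D\bar F(M)$ is the matrix $\bar a$
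corresponding to the field $a(x)=D_{M}F(M+D^{2}v_{M}(x),x)$.
\end{theorem}

Sections \ref{sec.gen} and \ref{sec.app} prepare the proof of Theorem
\ref{thm.main}, which is given in Section \ref{sec.proof}. The other
three theorems are derived from it in Sections \ref{sec.hess} and
\ref{sec.last}.

\section{A general estimate}
\label{sec.gen}

We start from Caffarelli's version of Lin's estimate. It is Lemma 7.8
of \cite{CC}, up to normalization and covering a ball with cubes.

\begin{lemma}
\label{lem.lin}
There is a $\gamma=\gamma(d,\delta)\in(0,1)$ with the following
property. Let $w,h\in C(\bar B_{1})$, $\cM^{-}(D^{2}w)\leq h$ in
$B_{1}$, and $t>0$. Then for every $x\in B_{1/2}$ outside a set of
measure at most
$$
Nt^{-\gamma}\big(\sup_{B_{1}}|w|
+\|h_{+}\|_{\cL_{d}(B_{1})}\big)^{\gamma}
$$
there is a $p\in\bR^{d}$ such that
\begin{equation}
\label{eq.touch}
w(y)\geq w(x)+\langle p,y-x\rangle-t|y-x|^{2}\quad
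\text{for all}\quad y\in B_{1}.
\end{equation}
\end{lemma}

Suppose that $h\geq0$ and
\begin{equation}
\label{eq.pucci}
\cM^{-}(D^{2}w)\leq h,\qquad\cM^{+}(D^{2}w)\geq-h
\end{equation}
near $\bar B_{R}$. Apply the lemma to $\pm R^{-2}w(Rx)$ and note that
two paraboloids touching $w$ at the same point from opposite sides
have the same gradient there. This gives
\begin{multline}
\label{eq.scaled}
|B_{R/2}|^{-1}\big|\{x\in B_{R/2}:\Theta_{R/2}(w(x+\cdot))>t\}\big|\\
\leq Nt^{-\gamma}\Big(R^{-2}\sup_{B_{R}}|w|\Big)^{\gamma}
+Nt^{-\gamma}\Big(R^{-d}\int_{B_{R}}h^{d}\,dx\Big)^{\gamma/d}.
\end{multline}

The whole paper rests on the next theorem. Its point is that the size
of $w$ does not enter the estimate.

\begin{theorem}
\label{thm.key}
Let $w\in\cW$, let $h\geq0$ be a bounded stationary field, and let
\eqref{eq.pucci} hold in $\bR^{d}$ almost surely. Then for all $t>0$
$$
P(\Theta(w)>t)\leq N(\|h\|_{d}/t)^{\gamma}.
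$$
\end{theorem}

Proof. Fix $r<\infty$ and take $R\geq2r$. By Definition \ref{def.W}
(b), the distribution of $\Theta_{r}(w(x+\cdot))$ is independent of
$x$. Therefore, $P(\Theta_{r}(w)>t)$ does not exceed the expectation
of the left-hand side of \eqref{eq.scaled}. This side is at most one,
so that by Jensen's inequality
$$
P(\Theta_{r}(w)>t)\leq
E\min\Big(1,Nt^{-\gamma}\big(R^{-2}\sup_{B_{R}}|w|\big)^{\gamma}\Big)
+Nt^{-\gamma}\|h\|_{d}^{\gamma}.
$$
As $R\to\infty$, the first term on the right tends to zero by
Definition \ref{def.W} (a) and dominated convergence. After that we
let $r\to\infty$, and this proves the theorem.

The ABP estimate has a similar counterpart. Here and below we use
Wiener's ergodic theorem: for any bounded random variable $\xi$, the
average of $\xi(\tau_{x}\omega)$ over $x\in B_{R}$ tends to $E\xi$
almost surely as $R\to\infty$.

\begin{lemma}
\label{lem.abp}
Let $w\in\cW$, let $h\geq0$ be a bounded stationary field, and let $c$
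be a constant such that $\cM^{+}(D^{2}w)\geq c-h$ in $\bR^{d}$ almost
surely. Then $c\leq N\|h\|_{d}$.
\end{lemma}

Proof. We may assume that $b:=c\delta/(2d)>0$. Since
$\cM^{+}(2bI)=c$, the function $z=w+b(R^{2}-|x|^{2})$ satisfies
$\cM^{+}(D^{2}z)\geq-h$. By the ABP estimate
$$
w(0)+bR^{2}\leq\sup_{B_{R}}|w|+NR\|h\|_{\cL_{d}(B_{R})}.
$$
Dividing by $R^{2}$ and letting $R\to\infty$ proves the lemma.

\section{Application to approximate correctors}
\label{sec.app}

In this section $M$ is fixed. Observe that Assumption \ref{as.main}
(iii) is inherited by $F(M+\cdot,x)$ and by its rescalings. We will
also use the fact that, for bounded $z$ and $\lambda>0$,
\begin{equation}
\label{eq.mp}
\cM^{+}(D^{2}z)\geq\lambda z\quad\text{in}\quad\bR^{d}
\quad\Longrightarrow\quad z\leq0.
\end{equation}
Indeed, by looking at a maximum point of $z-\eta|x|^{2}$, where
$\eta>0$, we find that
$z(x)\leq\eta|x|^{2}+2d\eta/(\delta\lambda)$ for all $x$.

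\begin{lemma}
\label{lem.approx}
For any $\varepsilon>0$ and $\omega$, equation \eqref{eq.approx} has a
unique bounded solution $v^{\varepsilon}$. Furthermore,

(i) the functions $\varepsilon^{2}v^{\varepsilon}(x/\varepsilon)$ are
bounded by $K_{M}$ and are H\"older continuous on $\bR^{d}$ uniformly
with respect to $\varepsilon$ and $\omega$;

(ii) within the class of continuous $F(M,x)$ satisfying Assumption
\ref{as.main} (ii), (iii) with given $\delta$ and $K$, the mapping
$F\mapsto v^{\varepsilon}$ is continuous with respect to locally
uniform convergence;

(iii) $v^{\varepsilon}$ is a stationary random field.
\end{lemma}

Proof. The Dirichlet problem in a smooth bounded domain is solvable
for any continuous uniformly elliptic operator which is nonincreasing
in the unknown function (see \cite{CKLS}). Solve \eqref{eq.approx} in
$B_{R}$ with zero boundary data. Considering the extremum points of
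the solution shows that it is bounded by $K_{M}\varepsilon^{-2}$. By
the Krylov--Safonov estimate and stability we can send $R\to\infty$
along a sequence, which proves existence. Uniqueness follows from
Assumption \ref{as.main} (iii) and \eqref{eq.mp}.

The functions in (i) satisfy \eqref{eq.pucci} with $h=2K_{M}$, so that
(i) follows from the Krylov--Safonov estimate. Assertion (ii) is a
consequence of (i), stability, and uniqueness. It implies that
$v^{\varepsilon}$ is measurable in $\omega$, and stationarity follows
from uniqueness. This proves the lemma.

\begin{lemma}
\label{lem.const}
For any sequence $\varepsilon_{k}\downarrow0$ there is a constant $c$
such that $\|\varepsilon_{k}^{2}v^{\varepsilon_{k}}-c\|_{d}\to0$.
\end{lemma}

Proof. Set $v_{k}=v^{\varepsilon_{k}}$,
$g_{k}=\varepsilon_{k}^{2}v_{k}$, and
$u_{k}(x)=g_{k}(x/\varepsilon_{k})$. By Lemma \ref{lem.approx} (i),
\begin{equation}
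\label{eq.slow}
g_{k}(x)-g_{k}(0)\to0\quad\text{locally uniformly in $x$}.
\end{equation}
Hence $\limsup_{k}g_{k}(0)$ is invariant under all $\tau_{x}$ and
almost surely equals a constant $c$. By dominated convergence
$$
\eta_{j}:=\|(g_{j}-c)_{+}\|_{d}\to0.
$$
Since the $g_{j}$ are uniformly bounded, it suffices to show that, for
all $j$ and rational $s>0$,
\begin{equation}
\label{eq.lower}
P(g_{j}(0)\leq c-s)\leq N(\eta_{j}/s)^{\gamma}.
\end{equation}

Fix one $\omega$ for which $\limsup_{k}g_{k}(0)=c$ and the ergodic
theorem holds for the countably many variables $(g_{j}(0)-c)_{+}^{d}$
and $I_{g_{j}(0)\leq c-s}$. Below $k\to\infty$ along a subsequence such
that $u_{k}$ converges locally uniformly to a bounded function $u$ with
$u(0)=c$. Introduce
$$
z_{jk}(x)=u_{k}(x)-\varepsilon_{k}^{2}v_{j}(x/\varepsilon_{k}).
$$
For each $j$ the function $v_{j}$ is bounded, so that $z_{jk}\to u$
locally uniformly as $k\to\infty$. By Assumption \ref{as.main} (iii)
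\begin{equation}
\label{eq.z}
\cM^{+}(D^{2}z_{jk})\geq u_{k}-g_{j}(\cdot/\varepsilon_{k}).
\end{equation}

First we claim that
\begin{equation}
\label{eq.u}
\cM^{+}(D^{2}u)\geq u-c\quad\text{in}\quad\bR^{d}.
\end{equation}
If not, there are a quadratic polynomial $Q$, a ball $B$ with center
$x_{0}$, and $\sigma>0$ such that $u(x_{0})=Q(x_{0})$,
$u-Q\leq-\sigma$ on $\partial B$, and $\cM^{+}(D^{2}Q)<u-c$ in
$\bar B$. Then \eqref{eq.z} shows that for large $k$
$$
\cM^{+}(D^{2}(z_{jk}-Q))\geq-(g_{j}(\cdot/\varepsilon_{k})-c)_{+}
\quad\text{in}\quad B.
$$
Take $R$ such that $B\subset B_{R}$. By the ABP estimate and the choice
of $\omega$,
$$
\sigma\leq NR\lim_{k}
\|(g_{j}(\cdot/\varepsilon_{k})-c)_{+}\|_{\cL_{d}(B_{R})}
\leq NR^{2}\eta_{j}.
$$
This is impossible for large $j$, and \eqref{eq.u} follows.

By \eqref{eq.u} and \eqref{eq.mp} we have $u\leq c$. Thus $c-u$ is
nonnegative, vanishes at the origin, and satisfies
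$\cM^{-}(D^{2}(c-u))\leq c-u$. By Hopf's strong maximum principle,
which is valid for viscosity supersolutions (see \cite{BD}),
$u\equiv c$.

Now we apply Lemma \ref{lem.lin} with
$$
w=c-z_{jk},\qquad h=g_{j}(\cdot/\varepsilon_{k})-u_{k},\qquad
t=s\delta/(4d),
$$
which is possible owing to \eqref{eq.z}. At any point $x$ at which
\eqref{eq.touch} holds we have $h(x)\geq\cM^{-}(-2tI)=-s/2$. If $k$ is
so large that $u_{k}>c-s/2$ in $B_{1}$, then
$g_{j}(x/\varepsilon_{k})>c-s$ at such a point. Consequently,
$$
|\{x\in B_{1/2}:g_{j}(x/\varepsilon_{k})\leq c-s\}|\leq
Ns^{-\gamma}\big(\sup_{B_{1}}|c-z_{jk}|
+\|h_{+}\|_{\cL_{d}(B_{1})}\big)^{\gamma}.
$$
As $k\to\infty$, the left-hand side tends to
$|B_{1/2}|P(g_{j}(0)\leq c-s)$, the supremum tends to zero, and the norm
tends to $|B_{1}|^{1/d}\eta_{j}$. This yields \eqref{eq.lower} and
proves the lemma.

\section{Proof of Theorem \ref{thm.main}}
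\label{sec.proof}

For $w\in C(\bR^{d})$ let $\Pi w=w-\ell$, where $\ell$ is the affine
function which coincides with $w$ at the origin and at the $d$ basis
vectors. Since $\Pi$ annihilates affine functions,
\begin{equation}
\label{eq.Pi}
|\Pi w(x)|\leq N\Theta(w)(1+|x|^{2}).
\end{equation}

Fix $M$, take any sequence $\varepsilon_{k}\downarrow0$, and let $c$,
$v_{k}$, $g_{k}$ be as in Lemma \ref{lem.const} and its proof. After
passing to a subsequence we have $\|g_{k}-c\|_{d}\leq4^{-k}$, so that
$g_{k}(0)\to c$ almost surely. The bounded stationary field
$v_{k+1}-v_{k}$ satisfies \eqref{eq.pucci} with $h=|g_{k+1}-g_{k}|$. By
Theorem \ref{thm.key}, $\Theta(v_{k+1}-v_{k})$ is finite almost surely
and
$$
P\big(\Theta(v_{k+1}-v_{k})>2^{-k}\big)\leq N2^{-\gamma k}.
$$
By the Borel--Cantelli lemma $\sum_{k}\Theta(v_{k+1}-v_{k})<\infty$
almost surely. In light of \eqref{eq.Pi}, almost surely $\Pi v_{k}$
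converges in the norm
$$
\sup_{x\in\bR^{d}}\frac{|w(x)|}{1+|x|^{2}}.
$$
Each $\Pi v_{k}$ grows at most linearly, and the functions which are
$o(|x|^{2})$ form a closed subspace for this norm. Hence the limit is
$o(|x|^{2})$.

Let $\Omega_{M}$ be the event on which $g_{k}(0)\to c$ and $\Pi v_{k}$
converges locally uniformly to a function which is $o(|x|^{2})$. Call
this function $v_{M}$, and set $v_{M}=0$ outside $\Omega_{M}$. We have
shown that $P(\Omega_{M})=1$. By stationarity
$$
\Pi\big[v_{k}(\cdot,\tau_{y}\omega)\big]
=\Pi\big[(\Pi v_{k})(\cdot+y,\omega)\big].
$$
Together with \eqref{eq.slow} this shows that $\Omega_{M}$ is invariant
and that $v_{M}$ satisfies Definition \ref{def.W} (b) on it. Thus
$v_{M}\in\cW$. Furthermore, $F(M+D^{2}\Pi v_{k},x)=g_{k}$, and on
$\Omega_{M}$ we have $g_{k}\to c$ locally uniformly. By stability,
$$
F(M+D^{2}v_{M},x)=c\quad\text{in}\quad\bR^{d},
$$
which proves existence. Note that $|c|\leq K_{M}$.

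Next, let $v,v'\in\cW$ almost surely satisfy $F(M+D^{2}v,x)=c$ and
$F(M'+D^{2}v',x)=c'$ with some constants $c,c'$. Assumption
\ref{as.main} (iii), applied to $Q_{M}+v$ and $Q_{M'}+v'$, gives
\begin{equation}
\label{eq.diff}
\cM^{+}(D^{2}(v-v'))\geq c-c'-\cM^{+}(M-M').
\end{equation}
By Lemma \ref{lem.abp} with $h=0$ we get $c-c'\leq\cM^{+}(M-M')$. The
roles of the two solutions can be interchanged. Therefore, $c$ is
determined by $M$, and $\bar F(M):=c$ satisfies \eqref{eq.ell}.

Now \eqref{eq.diff} and the symmetric inequality show that $v-v'$
satisfies \eqref{eq.pucci} with $h=N|M-M'|$, and Theorem \ref{thm.key}
yields the second estimate in \eqref{eq.stab}. For $M=M'$ it says that
$\Theta(v-v')=0$, that is, $v-v'$ is affine almost surely.

The first estimate in \eqref{eq.stab} and estimate \eqref{eq.conv} also
follow from Theorem \ref{thm.key}, since $v_{M}$ and
$v_{M}-v^{\varepsilon}$ satisfy \eqref{eq.pucci} with $h=2K_{M}$ and
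$h=|\varepsilon^{2}v^{\varepsilon}-\bar F(M)|$, respectively. Finally,
we have seen that for every sequence $\varepsilon_{k}\downarrow0$ the
constant in Lemma \ref{lem.const} is $\bar F(M)$. Hence
$e(\varepsilon)\to0$, and the proof is complete.

\section{Proof of Theorem \ref{thm.hess}}
\label{sec.hess}

Definition \ref{def.W} (a) means that
$\varepsilon^{2}v_{M}(x/\varepsilon)\to0$ locally uniformly as
$\varepsilon\downarrow0$. This allows us to use the perturbed test
functions of Evans \cite{Ev} exactly as in the periodic case.

\begin{lemma}
\label{lem.test}
For almost every $\omega$ the following holds. If
$\varepsilon_{k}\to0$, $f$ is continuous,
$F(D^{2}u_{k},x/\varepsilon_{k})=f$ in an open set, and $u_{k}\to u$
locally uniformly, then $\bar F(D^{2}u)=f$ in this set.
\end{lemma}

Proof. Let $\omega\in\Omega_{M}$ for all $M$ with rational entries. If
$u$ is not a subsolution, then there is a quadratic polynomial $Q$ such
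that $u-Q$ has a strict local maximum at a point $x_{0}$ and
$\bar F(M)<f(x_{0})$, where $M=D^{2}Q$. By adding to $Q$ a small
positive quadratic form in $x-x_{0}$ we can make $M$ rational. For
large $k$ the functions
$u_{k}-Q-\varepsilon_{k}^{2}v_{M}(\cdot/\varepsilon_{k})$ have local
maxima at some points $x_{k}\to x_{0}$. By Assumption \ref{as.main}
(iii) we get $0\geq f(x_{k})-\bar F(M)$, which is a contradiction. In
the same way one sees that $u$ is a supersolution, and the lemma
follows.

We turn to the theorem. The solutions $u_{\varepsilon}$ and $u$ exist
by \cite{CKLS} and are unique by Assumption \ref{as.main} (iii), which
holds for $\bar F$ by Remark \ref{rem.comp}. The Krylov--Safonov
estimate and the usual barriers at exterior balls show that the
$u_{\varepsilon}$ are bounded and equicontinuous in $\bar G$. They are
measurable in $\omega$ for the same reason as in Lemma
\ref{lem.approx}. By Lemma \ref{lem.test}, almost surely
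$u_{\varepsilon}\to u$ uniformly.

Fix $t>0$ and denote by $\pi_{\varepsilon}(x)$ the probability that the
norm of the left-hand side of \eqref{eq.two} exceeds $4t$. We have to
show that $\int_{G}\pi_{\varepsilon}\,dx\to0$.

Let $x_{0}\in G$ be a point at which $u$ has a second-order Taylor
polynomial $Q$ and $D^{2}u$ is approximately continuous. Almost every
point is of this kind. For $M=D^{2}u(x_{0})$ we have
$\bar F(M)=f(x_{0})$, so that
$$
w_{\varepsilon}:=u_{\varepsilon}-Q
-\varepsilon^{2}v_{M}(\cdot/\varepsilon)
$$
satisfies \eqref{eq.pucci} in $G$ with $h=|f-f(x_{0})|$. For almost
every $x$, the left-hand side of \eqref{eq.two} almost surely equals
$$
D^{2}w_{\varepsilon}(x)+[M-D^{2}u(x)]
+[\Psi(M,\tau_{x/\varepsilon}\omega)
-\Psi(D^{2}u(x),\tau_{x/\varepsilon}\omega)].
$$
Since $|D^{2}w(0)|\leq2\Theta_{r}(w)$ whenever $D^{2}w(0)$ exists,
\eqref{eq.stab} implies that
$$
\pi_{\varepsilon}(x)\leq P(|D^{2}w_{\varepsilon}(x)|>2t)+N\chi(x),
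\quad\chi:=\min\big(1,t^{-\gamma}|D^{2}u-M|^{\gamma}\big).
$$

Apply \eqref{eq.scaled} to $w_{\varepsilon}$ in a small ball
$B_{r}(x_{0})$. Its left-hand side is at most one, and almost surely
$w_{\varepsilon}\to u-Q$ uniformly. Hence by Fatou's lemma
\begin{multline*}
\limsup_{\varepsilon\downarrow0}\,r^{-d}
\int_{B_{r/2}(x_{0})}\pi_{\varepsilon}\,dx\leq
Nt^{-\gamma}\Big(r^{-2}\sup_{B_{r}(x_{0})}|u-Q|\Big)^{\gamma}\\
+Nt^{-\gamma}\sup_{B_{r}(x_{0})}|f-f(x_{0})|^{\gamma}
+Nr^{-d}\int_{B_{r}(x_{0})}\chi\,dx.
\end{multline*}
The right-hand side tends to zero with $r$. By Lebesgue's
differentiation theorem, every weak limit in $\cL_{2}(G)$ of
$\pi_{\varepsilon}$ as $\varepsilon\downarrow0$ vanishes almost
everywhere. Since $0\leq\pi_{\varepsilon}\leq1$, this proves the
theorem.

\section{Proofs of Theorems \ref{thm.lin} and \ref{thm.C1}}
\label{sec.last}

{\bf Proof of Theorem \ref{thm.lin}}. Once correctors are available,
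we can follow the compactness method of Avellaneda and Lin \cite{AvL}.
As in \cite{GNO}, no rate is needed because at each step we subtract
an exact solution.

Fix an $\omega$ for which Lemma \ref{lem.test} holds and all $v_{M}$
satisfy \eqref{eq.cell}. There is an $N_{0}=N_{0}(d,\delta)$ such that,
if $\tr\bar aD^{2}\bar u=0$ and $|\bar u|\leq1$ in $B_{1}$, then the
second-order Taylor polynomial $T$ of $\bar u$ at the origin satisfies
$|D^{2}T|\leq N_{0}$ and $|\bar u-T|\leq N_{0}|x|^{3}$ in $B_{1/2}$.
Choose $\theta\in(0,1/2)$ so that
$2N_{0}\theta^{3}\leq\theta^{2+\alpha}$.

We claim that there is an $r_{*}$ with the following property. If
$R\geq r_{*}$, $Lu=0$ in $B_{R}$, and $|u|\leq R^{2}$, then there is a
$q=\ell+Q_{M}+v_{M}\in\cH$ such that
\begin{equation}
\label{eq.step}
|M|\leq N_{0},\qquad|u-q|\leq\theta^{2+\alpha}R^{2}
\quad\text{in}\quad B_{\theta R}.
\end{equation}
Otherwise this fails for some $R_{k}\to\infty$ and $u_{k}$. By the
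Krylov--Safonov estimate we may assume that $R_{k}^{-2}u_{k}(R_{k}x)$
converges locally uniformly in $B_{1}$ to a function $\bar u$. By Lemma
\ref{lem.test}, $\tr\bar aD^{2}\bar u=0$. With $T$ as above and
$M=D^{2}T$, the function $R_{k}^{2}T(x/R_{k})+v_{M}(x)$ belongs to
$\cH$ and satisfies \eqref{eq.step} for large $k$. This contradiction
proves the claim. Since $v_{M}$ is linear in $M$, we can increase
$r_{*}$ so as to also have $|v_{M}|\leq|M|r^{2}$ in $B_{r}$ for all $M$
and $r\geq r_{*}$.

To prove (i) we may assume that $\sup_{B_{R}}|u|=R^{2}$. Take the
integer $m\geq0$ such that $\theta^{m+1}R<r\leq\theta^{m}R$. Apply the
claim successively, for $i=0,...,m-1$, in $B_{\theta^{i}R}$ to
$\theta^{-i\alpha}$ times the remainder left by the previous steps.
This gives a $q=\ell+Q_{M}+v_{M}\in\cH$ such that
$$
|M|\leq N_{0}\sum_{i\geq0}\theta^{i\alpha},\qquad
|u-q|\leq\theta^{m(2+\alpha)}R^{2}\quad\text{in}\quad B_{r}.
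$$
The first estimate in (i) follows. So does the second one, because
$|q-\ell|\leq2|M|r^{2}$ in $B_{r}$.

To prove (ii), take $\alpha>\nu-2$ and let $R\to\infty$ in the first
estimate. Since $\cH$ is finite dimensional, in every ball $B_{r}$ the
function $u$ coincides with an element of $\cH$. For the same reason
the restriction to $B_{r}$ is one-to-one on $\cH$ for large $r$, so
that this element is then independent of $r$. Thus
$u=\ell+Q_{M}+v_{M}$. If $u=o(|x|^{2})$, then $M=0$ and $u=\ell$. This
proves the theorem.

For the remaining theorem we need to know that $\bar a$ depends
continuously on $a$.

\begin{lemma}
\label{lem.cont}
Let $a_{j}$ and $a$ be stationary $\bS_{\delta}$-valued fields,
continuous in $x$, such that almost surely $a_{j}\to a$ locally
uniformly. Then $\bar a_{j}\to\bar a$.
\end{lemma}

Proof. Fix $M$ and set $c_{j}=\tr\bar a_{j}M$, $c=\tr\bar aM$. Let
$v_{j,M}$ and $v_{j}^{\varepsilon}$ be the corrector and the solution
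of \eqref{eq.approx} corresponding to $a_{j}$. The field
$w=v_{j,M}-v_{j}^{\varepsilon}$ is in $\cW$ and
$$
\cM^{+}(D^{2}(\pm w))\geq\pm(c_{j}-c)
-|\varepsilon^{2}v_{j}^{\varepsilon}-c|.
$$
By Lemma \ref{lem.abp},
$|c_{j}-c|\leq N\|\varepsilon^{2}v_{j}^{\varepsilon}-c\|_{d}$. By Lemma
\ref{lem.approx} (ii) and dominated convergence, the last norm tends as
$j\to\infty$ to the number $e(\varepsilon)$ corresponding to $a$.
Letting $\varepsilon\downarrow0$ proves the lemma.

{\bf Proof of Theorem \ref{thm.C1}}. Under our assumptions the
solutions of $F(D^{2}u,x)=\text{const}$ are in $C^{2+\alpha}_{loc}$ for
some $\alpha>0$ and admit the corresponding interior estimates
(Theorems 6.6 and 8.1 of \cite{CC}). In particular,
$H_{M}:=M+D^{2}v_{M}$ is continuous in $x$. For $M,M'\in\bS$ define
$$
a_{M,M'}(x)=\int_{0}^{1}
D_{M}F\big((1-s)H_{M}(x)+sH_{M'}(x),x\big)\,ds
$$
on $\Omega_{M}\cap\Omega_{M'}$, and let $a_{M,M'}=I$ outside this
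invariant event. This field is stationary, $\bS_{\delta}$-valued, and
continuous in $x$. Almost surely
$$
\tr a_{M,M'}\big(M'-M+D^{2}(v_{M'}-v_{M})\big)=\bar F(M')-\bar F(M).
$$
Thus $v_{M'}-v_{M}\in\cW$ is a corrector for a linear operator, and by
the uniqueness in Theorem \ref{thm.main}
\begin{equation}
\label{eq.mean}
\bar F(M')-\bar F(M)=\tr\bar a_{M,M'}(M'-M).
\end{equation}

Now let $M_{j},M_{j}'\to M$. By \eqref{eq.stab} and \eqref{eq.Pi}, any
subsequence has a further one along which $\Pi v_{M_{j}}$ and
$\Pi v_{M'_{j}}$ almost surely converge to $\Pi v_{M}$ locally
uniformly. By the interior estimates so do their second-order
derivatives, and hence $a_{M_{j},M_{j}'}\to a_{M,M}$ in the same sense.
Lemma \ref{lem.cont} now shows that
$\bar a_{M_{j},M_{j}'}\to\bar a_{M,M}$ along the whole sequence.

By taking $M_{j}=M$ and using \eqref{eq.mean} we see that $\bar F$ is
differentiable at $M$ and $D\bar F(M)=\bar a_{M,M}$. By taking
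$M_{j}=M_{j}'$ we see that $D\bar F$ is continuous. This proves the
theorem.

\end{document}
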